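\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prg}[thm]{}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\Qq}{{\mathbb Q}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Wirsing's Theorem in Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}
By Wirsing's theorem, the points of $\Pp^1$ of degree at most $d$ over a number
field approach finitely many algebraic targets, at finitely many places, with
exponent at most $2d$, and this exponent is exact (\cite{Wi}; see \cite{Le} for
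this form). For $d=1$ there is a theory in every dimension. On $\Pp^n$ the
exponent is $(n+1)/n$, by the Subspace Theorem, and arbitrary polarized varieties
are treated in \cite{FW}, \cite{MR}, \cite{RW2}, \cite{RV}. What is the exponent
when both the dimension and the degree exceed one? The lack of a systematic
theory for such points is pointed out in \cite{Gr}. The inequalities of
\cite{RW1}, \cite{Le}, \cite{Zh} concern divisors, and their constants grow at
least linearly with $d$. For target points in $\Pp^n$, projection to a line gives
$2d$, and Vojta's inequality with discriminant term gives $(2d+n-1)/n$. We show
that the true growth is $d^{1/n}$. On any polarized variety $(X,L)$ of dimension
$n$, outside a proper closed subset, the exponent for smooth target points is at
most
$$
\frac{n+1}{n}\Big(\frac{d}{L^n}\Big)^{1/n},
$$
and on every $(X,L)$ this value is attained for infinitely many $d$
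(Theorem~\ref{th:points}). For linear targets of codimension $c$ in $\Pp^n$ the
order of growth is $d^{1/c}$ (Proposition~\ref{pr:linear}). We also prove that a
sufficiently general real algebraic point of $\Pp^n$ is approximated by
$k$-dimensional subvarieties of degree at most $d$ with an exponent of exact
order $d^{(k+1)/(n-k)}$ (Theorem~\ref{th:cycles}).

All upper bounds come from one inequality (Theorem~\ref{th:main}), which contains
both Schmidt's and Wirsing's theorems. In the method of Faltings and W\"ustholz a
filtration contributes the mean of its weights. For points of degree $d$ we find
that it contributes the mean of the lowest $d$-th part of its weights. To see
this we form the determinant of $N$ points of $\Pp^{N-1}$, multiply over all
choices of their conjugates, and apply the tensor product theorem of \cite{FW}.
For $N=2$ this product is a resultant; resultants and a random choice of
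conjugates already occur in \cite{Wi}. Determinants of nearby points are familiar
from \cite{BP}, \cite{La}, and symmetric functions of conjugates are used in
\cite{Sc}, \cite{RW1}, \cite{Le}. Like the Subspace Theorem, our upper bounds are
ineffective.

\section{Preliminaries}

\begin{prg}
Let $K$ be a number field and $M_K$ its set of places. The absolute values are
normalized so that $\prod_{v|p}|x|_v=|x|_p$ for $x\in\Qq$ and $p\leq\infty$. We
fix an extension of each $|\cdot|_v$ to $\Kb$ and put $\|x\|_v=\max_i|x_i|_v$ for
$x\in\Kb^N$. The degree of a point $P$ is $[K(P):K]$. Suppose that
$P\in\Pp^{N-1}(\Kb)$ has degree $d$, conjugates $P^{(1)},\dots,P^{(d)}$, and
coordinates $x\in K(P)^N$. Its absolute height is
\begin{equation}\label{eq:height}
h(P)=\frac1d\sum_{v\in M_K}\sum_{j=1}^d\log\|x^{(j)}\|_v .
\end{equation}
For a linear form $\ell$ over $\Kb$ put
$\lambda_{\ell,v}(P)=\log(\|x\|_v/|\ell(x)|_v)$. Throughout, $S\subset M_K$ is a
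finite set containing the infinite places.

We use the Subspace Theorem in the following form (\cite{BG}, Theorem 7.2.2). For
$v\in S$ let $\ell_{v,1},\dots,\ell_{v,m}$ be independent linear forms in $m$
variables over $\Kb$, and let $\eta>0$. Then all $Q\in\Pp^{m-1}(K)$ outside
finitely many hyperplanes satisfy
\begin{equation}\label{eq:schmidt}
\sum_{v\in S}\sum_{i=1}^m\lambda_{\ell_{v,i},v}(Q)\leq(m+\eta)h(Q)+O(1).
\end{equation}
\end{prg}

\begin{prg}\label{prg:local}
Let $X$ be a geometrically integral projective variety over $K$ of dimension
$n\geq1$, and let $L$ be an ample line bundle on $X$. A proper closed subscheme
$Z\subset X_{\Kb}$ with ideal $I_Z$ has local heights $\lambda_{Z,v}\geq0$,
defined up to $O(1)$ (\cite{Si2}). They are compatible with inverse images. For a
disjoint union they are the maximum of the local heights of the parts, and for a
point they are minus the logarithm of the $v$-adic distance. If
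$0\neq s\in H^0(X_{\Kb},L^{\otimes k}\otimes I_Z^a)$, then
\begin{equation}\label{eq:vanish}
\lambda_{\operatorname{div}(s),v}\geq a\lambda_{Z,v}-O(1).
\end{equation}
For a finite set $T$ of such subschemes and a point $P$ of degree $\delta$ we put
$$
m_S(T,P)=\frac1\delta\sum_{v\in S}\sum_{j=1}^{\delta}
\max_{Z\in T}\lambda_{Z,v}(P^{(j)}).
$$
\end{prg}

\begin{prg}
A \emph{weight} on a vector space $W$ is a function $\nu:W\to\Rr\cup\{\infty\}$
which is infinite only at $0$, is invariant under nonzero scalars, and satisfies
$\nu(w+w')\geq\min(\nu(w),\nu(w'))$. A basis $(w_i)$ is \emph{adapted} if
$\nu(\sum c_iw_i)=\min_{c_i\neq0}\nu(w_i)$. In finite dimension adapted bases
exist, and an adapted basis of a subspace extends to one of the whole space. For
a subspace $U\neq0$ of finite dimension, the \emph{expected value} $E_\nu(U)$ is
the mean of $\nu$ over an adapted basis of $U$.

We extend $\nu$ to $W^{\otimes N}$ by letting $\nu(F)$ be the supremum, over all
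expressions $F=\sum_\alpha w_{\alpha,1}\otimes\cdots\otimes w_{\alpha,N}$, of
$\min_\alpha\sum_r\nu(w_{\alpha,r})$. The tensor products of the elements of an
adapted basis form an adapted basis, with additive weights. Hence this extension
commutes with restriction to subspaces of $W$. If $W$ is an algebra and $\nu$ is
a valuation, then $\nu(FF')\geq\nu(F)+\nu(F')$ on $W^{\otimes N}$.

Given finitely many weights on a space of finite dimension, call
$\sum_\nu E_\nu(U)$ the \emph{slope} of the subspace $U$. There is a unique
largest subspace of maximal slope. In characteristic zero the maximal slope of a
tensor product is the sum of the maximal slopes of the factors (\cite{FW},
Theorem 4.1; see also \cite{To}; the case of real weights follows from that of
rational weights by continuity).

\begin{prop}\label{pr:tensor}
Let $W$ be a $K$-vector space of finite dimension and let $\nu_v$, $v\in S$, be
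weights on $W\otimes\Kb$. Suppose that $\sum_vE_{\nu_v}(U\otimes\Kb)\leq\mu$ for
all nonzero $K$-subspaces $U\subseteq W$. Then $\sum_v\nu_v(F)\leq N\mu$ for all
nonzero $F\in W^{\otimes N}$.
\end{prop}

\begin{proof}
Choose a finite Galois extension $K'/K$ over which all $\nu_v$ have adapted
bases. Equip $W\otimes K'$ with the weights $\nu_v\circ\sigma/[K':K]$, where
$v\in S$ and $\sigma\in\operatorname{Gal}(K'/K)$. This does not change the slopes
of the $K$-subspaces of $W$ or of $W^{\otimes N}$. The largest subspace of
maximal slope in $W\otimes K'$ is Galois stable, hence defined over $K$, so its
slope is at most $\mu$. Now apply the tensor product theorem to the line spanned
by $F$.
\end{proof}
\end{prg}

\section{Determinants}

\begin{prg}
Fix $N\geq2$ and $d\geq1$. Let $B$ be a binomial random variable with $N$ trials
and success probability $1/d$, and put
$$
p_i=\operatorname{Prob}(B\geq i),\qquad i=1,\dots,N.
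$$
Let $\mathcal B$ be a nonempty finite set of bases of the space of linear forms
on $\Kb^N$. Given a place $v$, a point $P$ and a basis in $\mathcal B$, arrange
the $N$ numbers $\lambda_{\ell,v}(P)$, for $\ell$ in this basis, as
$\lambda_1\leq\cdots\leq\lambda_N$. Let $\Lambda_v(P)$ be the maximum of
$\sum_ip_i\lambda_i$ over the bases in $\mathcal B$.

\begin{thm}\label{th:main}
Let $\varepsilon>0$. All points $P\in\Pp^{N-1}(\Kb)$ of degree $d$ outside
finitely many hyperplanes satisfy
\begin{equation}\label{eq:main}
\sum_{v\in S}\sum_{j=1}^d\Lambda_v(P^{(j)})\leq(N+\varepsilon)h(P).
\end{equation}
\end{thm}

\begin{proof}
Suppose not. There are countably many hyperplanes over $\Kb$, so there is a
sequence $(P_s)$ of points of degree $d$, violating \eqref{eq:main}, of which
every hyperplane contains only finitely many terms. By Northcott's theorem
$h_s=h(P_s)$ tends to infinity. Choose coordinates $x_s$ for $P_s$ with first
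entry $1$, and number the conjugates of each $P_s$. After passing to a
subsequence, the maximum defining $\Lambda_v(P_s^{(j)})$ is attained for all $s$
by the same ordered basis $\ell_{v,j,1},\dots,\ell_{v,j,N}$.

\emph{Step 1: valuations.} Fix a nonprincipal ultrafilter on the set of indices
$s$; all limits are taken along it. The sequences $(x_s^{(j)})_s$ define vectors
$y_1,\dots,y_d$ with entries in the ultrapower of $\Kb$, which is a field. Let
$A$ be the $\Kb$-algebra generated by these entries. It is a domain. By the
choice of $(P_s)$, the $N$ entries of each $y_j$ are linearly independent over
$\Kb$.

A nonzero $a\in A$ is represented by algebraic numbers $a_s$ of bounded degree
and of height $O(h_s)$. By Liouville's inequality
$$
\nu_v(a)=-\lim\frac{\log|a_s|_v}{h_s}
$$
is finite. Since $h_s\to\infty$, this defines a valuation on $A$ which is trivial
on $\Kb$, also when $v$ is infinite. Put
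$$
b_{v,j}=\lim\frac{\log\|x_s^{(j)}\|_v}{h_s},\qquad
b=\sum_{v\in S}\sum_{j=1}^db_{v,j},\qquad
\lambda_{v,j,i}=\nu_v(\ell_{v,j,i}(y_j))+b_{v,j}.
$$
Then $\lambda_{v,j,1}\leq\cdots\leq\lambda_{v,j,N}$, and our assumption gives
\begin{equation}\label{eq:assume}
\sum_{v\in S}\sum_{j=1}^d\sum_{i=1}^Np_i\lambda_{v,j,i}\geq N+\varepsilon .
\end{equation}

\emph{Step 2: symmetric functions.} Put $e=d^{N-1}$. Let $W\subset A$ be the
$K$-space of all $f(y_1,\dots,y_d)$, where $f$ is a polynomial over $K$ which is
symmetric in its $d$ vector variables and homogeneous of degree $e$ in each. The
elements of $W$ are represented by sequences in $K$. Expanding the coefficients
of a linear relation in a $K$-basis of $\Kb$, we see that $W\otimes\Kb$ embeds in
$A$. We claim that
\begin{equation}\label{eq:slope}
\sum_{v\in S}E_{\nu_v}(U\otimes\Kb)\leq e(d-b)
\end{equation}
for every nonzero $K$-subspace $U\subseteq W$.

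Let $f_1,\dots,f_m$ be polynomials giving a basis of $U$, and let $q_s\in K^m$ be
their vector of values at $(x_s^{(1)},\dots,x_s^{(d)})$. For any proper subspace
of $K^m$, the set of $s$ for which it contains $q_s$ is not in the ultrafilter. A
basis of $U\otimes\Kb$ adapted to $\nu_v$ is given by linear forms
$\ell_{v,1},\dots,\ell_{v,m}$ in the $f_i$. For a set of $s$ belonging to the
ultrafilter, \eqref{eq:schmidt} therefore yields
$$
-\sum_{v\in S}\sum_{i=1}^m\log|\ell_{v,i}(q_s)|_v
\leq m\sum_{v\notin S}\log\|q_s\|_v+\eta h(q_s)+O(1).
$$
We have $h(q_s)\leq edh_s+O(1)$ and, by \eqref{eq:height},
$$
\sum_{v\notin S}\log\|q_s\|_v
\leq e\Big(dh_s-\sum_{v\in S}\sum_{j=1}^d\log\|x_s^{(j)}\|_v\Big)+O(1).
$$
Divide by $mh_s$, take the limit, and let $\eta$ tend to $0$. This proves
\eqref{eq:slope}.

\emph{Step 3: the auxiliary tensor.} Since $\Kb$ is algebraically closed, the
tensor power $A^{\otimes N}$ over $\Kb$ is a domain. Write $a^{[r]}$ for the
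image of $a\in A$ in the $r$-th factor. For
$J=(j_1,\dots,j_N)\in\{1,\dots,d\}^N$ put
$$
\Delta_J=\det\big(y_{j_1}^{[1]},\dots,y_{j_N}^{[N]}\big),\qquad
F=\prod_J\Delta_J .
$$
The entries of each $y_j$ are linearly independent, so the $N!$ terms of
$\Delta_J$ are linearly independent. Hence $\Delta_J\neq0$ and $F\neq0$. For each
$r$, the integer polynomial defining $F$ is symmetric in
$y_1^{[r]},\dots,y_d^{[r]}$ and homogeneous of degree $e$ in each of them. Thus
$F\in W^{\otimes N}$. Proposition~\ref{pr:tensor} and \eqref{eq:slope} give
\begin{equation}\label{eq:upper}
\sum_{v\in S}\nu_v(F)\leq Ne(d-b)=Nd^N-Neb.
\end{equation}

\emph{Step 4: its weight.} Let $n_j=n_j(J)$ be the number of $r$ with $j_r=j$.
Group the $N$ vectors in $\Delta_J$ according to the value of $j_r$. By Laplace
expansion, $\Delta_J$ is a signed sum of products of $d$ minors, the $j$-th of
which has size $n_j$ and is formed from the vectors $y_j^{[r]}$ with $j_r=j$.
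Such a minor is a $\Kb$-linear combination of the determinants
$$
\det\big(\ell_{v,j,i}(y_j)^{[r]}\big)_{i\in I,\ j_r=j},\qquad
I\subseteq\{1,\dots,N\},\quad \#I=n_j .
$$
Every term of this determinant has weight
$\sum_{i\in I}(\lambda_{v,j,i}-b_{v,j})$, which is smallest for
$I=\{1,\dots,n_j\}$. Therefore
$$
\nu_v(\Delta_J)\geq\sum_{j=1}^d\Big(\sum_{i\leq n_j(J)}\lambda_{v,j,i}
-n_j(J)\,b_{v,j}\Big).
$$
For fixed $i$ and $j$, exactly $d^Np_i$ of the $J$ satisfy $n_j(J)\geq i$.
Moreover $\sum_Jn_j(J)=Ne$. Summing over $J$ and $v$ and using \eqref{eq:assume},
we get
$$
\sum_{v\in S}\nu_v(F)\geq(N+\varepsilon)d^N-Neb,
$$
which contradicts \eqref{eq:upper}.
\end{proof}

\begin{remark}
For $d=1$ all $p_i$ equal $1$, and we recover the Subspace Theorem. For $N=2$ we
have $p_2=1/d^2$, and \eqref{eq:main} gives $m_S(T,P)\leq(2d+\varepsilon)h(P)$
for finite $T\subset\Pp^1(\Kb)$, with finitely many exceptions. This is Wirsing's
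theorem.
\end{remark}
\end{prg}

\begin{prg}
Let $X$, $L$, $Z$ be as in {\bf\ref{prg:local}}. Take $k$ such that
$L^{\otimes k}$ is very ample, and put $N=h^0(X,L^{\otimes k})$. The largest $a$
with $s\in H^0(L^{\otimes k}\otimes I_Z^a)$ defines a weight on the sections $s$
of $L^{\otimes k}$ over $\Kb$. Let $a_1\leq\cdots\leq a_N$ be its values on an
adapted basis, and put
$$
g(u)=\int_0^ua_{\lceil t\rceil}\,dt\quad(0\leq u\leq N),\qquad
\beta_{d,k}(Z)=\frac{d\,g(N/d)}{kN}.
$$
Thus $k\beta_{d,k}(Z)$ is the mean of the lowest $d$-th part of the $a_i$. For
$d=1$ and $k\to\infty$ this gives the constant $\beta$ of \cite{MR}, \cite{RW2},
\cite{RV}.

\begin{thm}\label{th:beta}
Let $T$ be a finite set of proper closed subschemes of $X_{\Kb}$, and let
$0<\beta<\beta_{d,k}(Z)$ for all $Z\in T$. Then all points $P\in X(\Kb)$ of
degree at most $d$, outside finitely many divisors of the linear system
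$|L^{\otimes k}|$ over $\Kb$, satisfy
$$
m_S(T,P)\leq h_L(P)/\beta .
$$
\end{thm}

\begin{proof}
Embed $X$ in $\Pp^{N-1}$ by $L^{\otimes k}$, and let $\mathcal B$ consist of one
adapted basis for each $Z\in T$. Choose $\beta'>\beta$ with
$\beta'\leq\beta_{d,k}(Z)$ for all $Z\in T$. Consider the points of a fixed
degree $\delta\leq d$, and form $B$ and the $p_i$ with $\delta$ in place of $d$.
The function $g$ is convex and $g(0)=0$, so Jensen's inequality gives
$$
\sum_ip_ia_i={\mathbb E}\,g(B)\geq g(N/\delta)\geq\frac d\delta\,g(N/d)
\geq\frac{kN\beta'}{\delta}.
$$
By \eqref{eq:vanish}, the $i$-th smallest of the local heights of the basis
adapted to $Z$ is at least $a_i\lambda_{Z,v}-O(1)$. Hence
$\Lambda_v\geq(kN\beta'/\delta)\max_{Z\in T}\lambda_{Z,v}-O(1)$.
Theorem~\ref{th:main} now shows that, outside finitely many hyperplanes,
$$
kN\beta'\,m_S(T,P)\leq(N+\varepsilon)k\,h_L(P)+O(1).
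$$
For small $\varepsilon$ this implies the assertion except for points of bounded
height. These are finite in number, and we add one divisor through each of them.
\end{proof}
\end{prg}

\section{Smooth Points}

\begin{prg}
Let $\kappa_d(X,L)$ be the infimum of the numbers $\kappa$ with the following
property: for every $S$ and every finite set $T$ of smooth points of $X(\Kb)$,
the points $P$ of degree at most $d$ with $m_S(T,P)>\kappa h_L(P)$ are not
Zariski dense in $X$.

\begin{thm}\label{th:points}
For all $d\geq1$,
\begin{equation}\label{eq:kappa}
\kappa_d(X,L)\leq\frac{n+1}{n}\Big(\frac d{L^n}\Big)^{1/n}.
\end{equation}
Equality holds if $d=e^nL^n$, where $e\geq1$ is an integer such that
$L^{\otimes e}$ is generated by its global sections. In particular, the ratio of
the two sides of \eqref{eq:kappa} tends to $1$ as $d\to\infty$.
\end{thm}

\begin{proof}
Let $x$ be a smooth point. The first $i$ sections of an adapted basis are
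linearly independent modulo ${\mathfrak m}_x^{a_i+1}$. Hence
$i\leq\binom{n+a_i}{n}\leq(a_i+n)^n/n!$, that is, $a_i\geq(n!\,i)^{1/n}-n$.
Integration gives
\begin{equation}\label{eq:betapoint}
\beta_{d,k}(x)\geq\frac n{n+1}\Big(\frac{n!\,N}{d\,k^n}\Big)^{1/n}-\frac nk .
\end{equation}
As $n!N/k^n\to L^n$, inequality \eqref{eq:kappa} follows from
Theorem~\ref{th:beta}.

Now let $d=e^nL^n$. Choose $n+1$ sections of $L^{\otimes e}$ over $K$ without a
common zero. They define a finite surjective map $\varphi:X\to\Pp^n$ of degree
$d$. After a linear change of coordinates over $K$, it is \'etale above the
coordinate points $E_0,\dots,E_n$. Let $T$ be the set of all preimages of these
points. Let $q_0,\dots,q_n$ be distinct primes, and let $S$ contain the places
above them. For large $t$ consider the points
$$
Q=(q_0^{-\alpha_0}:\cdots:q_n^{-\alpha_n}),\qquad \alpha_i\in{\mathbb Z},\quad
|\alpha_i\log q_i-t|\leq\sqrt t .
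$$
Their coordinate vectors fill grids whose sides tend to infinity with $t$. So
these points are Zariski dense, even after discarding any bounded range of $t$.
We have
$$
h(Q)=\sum_i\alpha_i\log q_i-\min_i\alpha_i\log q_i=nt+O(\sqrt t),\qquad
\sum_{v|q_i}\lambda_{E_i,v}(Q)=\alpha_i\log q_i+O(1).
$$
The points $P\in\varphi^{-1}(Q)$ have degree at most $d$ and are Zariski dense in
$X$. All conjugates of $P$ lie above $Q$, and the fibres $\varphi^{-1}(E_i)$ are
reduced. By {\bf\ref{prg:local}},
$$
m_S(T,P)\geq(n+1)t-O(\sqrt t),\qquad h_L(P)=nt/e+O(\sqrt t).
$$
Thus $\kappa_d(X,L)\geq e(n+1)/n$, which is the right hand side of
\eqref{eq:kappa}. The last assertion follows, since every large $e$ is allowed
and $\kappa_d$ is nondecreasing in $d$.
\end{proof}

\begin{remark}
On $\Pp^n$ we get $\kappa_d\leq(1+1/n)d^{1/n}$, with equality whenever $d$ is an
$n$-th power. For the other $d$ we do not determine the exact value. Let us
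compare this with the inequality with discriminant term conjectured by Vojta
\cite{Vo}. A proof of it has recently been announced (see \cite{TTT},
Appendix~A); we do not use it. Apply that inequality to $n$ general hyperplanes
through each point of $T$, and bound the logarithmic discriminant by
$(2d-2)h(P)+O(1)$ as in \cite{Si1}. The result is $\kappa_d\leq(2d+n-1)/n$. Since
$d^{1/n}<1+(d-1)/n$, our bound is strictly smaller for all $n\geq2$ and $d\geq2$.
\end{remark}
\end{prg}

\section{Linear Subspaces}

\begin{prg}
Here $X=\Pp^n$, $L={\mathcal O}(1)$ and $1\leq c\leq n$.

\begin{prop}\label{pr:linear}
Let $T$ be a finite set of linear subspaces of codimension $c$, and let
$\kappa>\frac{c+1}c\big(\binom ncd\big)^{1/c}$. Then the points of degree at most
$d$ with $m_S(T,P)>\kappa h(P)$ are not Zariski dense. If $d$ is a $c$-th power
and $\kappa<\frac{c+1}cd^{1/c}$, they are Zariski dense for suitable $S$ and $T$.
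\end{prop}

\begin{proof}
For $Z=\{x_1=\cdots=x_c=0\}$ the monomials of degree $k$ form an adapted basis,
and the weight of a monomial is its degree in $x_1,\dots,x_c$. As $k\to\infty$,
the distribution of the numbers $a_i/k$ tends to that of the $c$-th smallest of
$n$ independent uniform variables on $[0,1]$. The probability that this variable
is at most $t$ does not exceed $\binom nct^c$. Hence
$$
\lim_{k\to\infty}\beta_{d,k}(Z)\geq
d\int_0^{1/d}\Big(u\Big/\binom nc\Big)^{1/c}du
=\frac c{c+1}\Big(\binom ncd\Big)^{-1/c},
$$
and Theorem~\ref{th:beta} gives the first assertion.

For the second, take the points $(x_0:\cdots:x_c)$ with $x_0\neq0$ constructed in
the proof of Theorem~\ref{th:points} for $\Pp^c$. Append the coordinates
$u_1x_0,\dots,u_{n-c}x_0$, with integers $1\leq u_i\leq t$. The new points are
Zariski dense in $\Pp^n$, their degrees are unchanged, and their heights grow by
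$O(\log t)$. Replace the target points by the cones over them with vertex
$\{x_0=\cdots=x_c=0\}$. This decreases $m_S$ by at most $O(1)$.
\end{proof}
\end{prg}

\section{Subvarieties near a Point}

\begin{prg}
From now on $K=\Qq$, $\overline\Qq\subset\Cc$, and
$\dist(x,y)=\|x\wedge y\|/(\|x\|\,\|y\|)$ on $\Pp^n(\Cc)$. We call
$\xi\in\Pp^n(\overline\Qq)$ \emph{$D$-general} if it lies on no hypersurface over
$\Qq$ of degree at most $D$. For such targets the exceptional set can be removed.

\begin{prop}\label{pr:general}
Given $n$, $d$ and $\varepsilon>0$, there is a $D$ with the following property.
If $\xi$ is $D$-general, then all $P\in\Pp^n(\overline\Qq)$ of degree
$\delta\leq d$ satisfy
$$
-\sum_{j=1}^\delta\log\dist(\xi,P^{(j)})
\leq\Big(\frac{n+1}n\,d^{1/n}+\varepsilon\Big)\delta\,h(P)+O(1),
$$
where $O(1)$ does not depend on $P$.
\end{prop}

\begin{proof}
By \eqref{eq:betapoint} and Theorem~\ref{th:beta}, the inequality holds outside
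finitely many hypersurfaces $\{f=0\}$ over $\overline\Qq$, whose degree $k$
depends only on $n$, $d$, $\varepsilon$. Put $D=dk$. Let $K'$ be a finite Galois
extension of $\Qq$ containing the coefficients of $f$, and suppose $f(P)=0$. The
fields $K'$ and $\Qq(P)$ are linearly disjoint over $K''=K'\cap\Qq(P)$, and
$[K'':\Qq]\leq d$. So the components of $f$ in a fixed $K''$-basis of $K'$ all
vanish at $P$. The norm to $\Qq$ of a nonzero component has degree at most $D$.
There are finitely many choices of $K''$. Hence the exceptional points and their
conjugates lie on finitely many hypersurfaces which miss $\xi$, and for them the
left hand side is bounded.
\end{proof}
\end{prg}

\begin{prg}\label{prg:elim}
Let $Z\subset\Pp^n$ be an irreducible subvariety over $\Qq$, of dimension $k<n$
and degree $\delta$. Write $\|F\|$ for the largest absolute value of a
coefficient of a polynomial $F$, and put $t(Z)=\log\|f_Z\|$, where $f_Z$ is the
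primitive integral Chow form of $Z$. For a closed point $P$ of degree $\delta$ we
have $t(P)=\delta h(P)+O(1)$. We need two facts from elimination theory
(\cite{NP}, Chapters 3, 5 and 7). In both, $O(1)$ depends only on $n$, $\delta$
and $r$.

(a) Let $F$ be an integral form of degree $r$ which does not vanish on $Z$. Then
every component $Z'$ of $Z\cap\{F=0\}$ has degree at most $r\delta$, and
$t(Z')\leq r\,t(Z)+\delta\log\|F\|+O(1)$.

(b) There is an integer polynomial $R_Z(\ell,F_1,\dots,F_k)$ in the coefficients
of a linear form $\ell$ and of $k$ forms $F_i$ of degree $r$, which vanishes
exactly when these forms have a common zero on $Z$. It is homogeneous of degree
$\delta r^k$ in $\ell$ and of degree $\delta r^{k-1}$ in each $F_i$, and
$\log\|R_Z\|\leq r^kt(Z)+O(1)$.
\end{prg}

\begin{prg}\label{prg:small}
Let $\xi=(1,\xi_1,\dots,\xi_n)$ be real, algebraic and $r$-general. Put
$N=\binom{n+r}n$ and let $\eta>0$. Then for all large $H$ there are $N$ linearly
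independent integral forms $F$ of degree $r$ with
\begin{equation}\label{eq:small}
\|F\|\leq H,\qquad|F(\xi)|\leq H^{1-N+\eta}.
\end{equation}
Indeed, the convex body $\|F\|\leq H$, $|F(\xi)|\leq H^{1-N}$ has volume
$\asymp1$. For any $\eta'>0$, Schmidt's theorem (\cite{Sc}, Chapter VI) gives
$|F(\xi)|\gg\|F\|^{1-N-\eta'}$ for nonzero integral $F$. So the first minimum of
the body is $\gg H^{-\eta'/N}$, and by Minkowski's second theorem the last is
$\ll H^{\eta'}$. Taking $\eta'$ small and rescaling $H$ gives \eqref{eq:small}.
\end{prg}

\begin{prg}
Let $\omega_{k,d}(\xi)$ be the supremum of the numbers $\omega$ such that
$\dist(\xi,Z(\Cc))<\exp(-\omega\,t(Z))$ for infinitely many irreducible
subvarieties $Z$ over $\Qq$ of dimension $k$ and degree at most $d$.

\begin{thm}\label{th:cycles}
There are $C_1,C_2>0$ depending only on $n$, and $D$ depending only on $n$ and
$d$, such that every real algebraic $D$-general point $\xi\in\Pp^n$ satisfies
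$$
C_1\,d^{(k+1)/(n-k)}\leq\omega_{k,d}(\xi)\leq C_2\,d^{(k+1)/(n-k)},
\qquad 0\leq k<n .
$$
\end{thm}

\begin{proof}
Put $c=n-k$. The implied constants below do not depend on $Z$ or $H$.

For the upper bound put $C=16\,n\cdot n!$, $r=\lceil(Cd)^{1/c}\rceil$ and
$N=\binom{n+r}n$. Then
\begin{equation}\label{eq:r}
dr^k\leq r^n/C\leq n!\,N/C .
\end{equation}
Take $D\geq\max(d,r)$ so large that Proposition~\ref{pr:general} holds for the
degree $r^n$ with $\varepsilon=1$; its coefficient is then at most $3r$.

Let $Z$ have dimension $k$ and degree at most $d$. It lies on a hypersurface over
$\Qq$ of degree at most $d$, so $\xi\notin Z$. Choose $z\in Z(\Cc)$ nearest to
$\xi$ and put $\lambda=-\log\dist(\xi,z)$. We may assume that $\lambda$ is large
and that $z_0=1$. Apply {\bf\ref{prg:small}} with $\eta=1/2$ and
$H=\exp(2\lambda/N)$. Since $R_Z$ is a nonzero polynomial of bounded degree,
there are linear combinations $F_1,\dots,F_k$ of the forms \eqref{eq:small}, with
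bounded integer coefficients, such that
$$
G(\ell)=R_Z(\ell,F_1,\dots,F_k)
$$
is a nonzero polynomial in $\ell$. By {\bf\ref{prg:elim}}(b) we have
$\|G\|\ll M$, where
$$
\log M=r^kt(Z)+kdr^{k-1}\log H .
$$
Let $\ell$ be a complex linear form with $\|\ell\|\leq1$ and $\ell(\xi)=0$. Then
$|\ell(z)|$ and all $|F_i(z)|/H$ are $\ll\exp(-\lambda)$. The polynomial $R_Z$
vanishes at the forms $\ell-\ell(z)x_0$ and $F_i-F_i(z)x_0^r$. By homogeneity and
the mean value theorem,
\begin{equation}\label{eq:Gsmall}
|G(\ell)|\ll M\exp(-\lambda).
\end{equation}

On the other hand, $Z\cap\{F_1=\cdots=F_k=0\}$ is finite. So $G$ is an integer
multiple of a product of Chow forms of closed points $P$, possibly repeated,
whose degrees add up to at most $r^n$. We use Gelfond's lemma: in bounded degree
the norm of polynomials is multiplicative up to bounded factors. It gives
$\sum_Pt(P)\leq\log M+O(1)$. For a unit vector $w$, the supremum of $|\ell(w)|$
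over the above forms $\ell$ is $\asymp\dist(\xi,w)$. We apply Gelfond's lemma to
the linear factors of $G$ on the space $\{\ell:\ell(\xi)=0\}$, and then
Proposition~\ref{pr:general}. Since $\|G\|\geq1$, we obtain
$$
\sup_\ell|G(\ell)|\gg\prod_P\prod_j\dist(\xi,P^{(j)})
\gg\prod_P\exp(-3r\,t(P))\gg M^{-3r}.
$$
Together with \eqref{eq:Gsmall} and \eqref{eq:r} this yields
$$
\lambda\leq4r\log M+O(1)=4r^{k+1}t(Z)+\frac{8kdr^k}N\lambda+O(1)
\leq4r^{k+1}t(Z)+\frac\lambda2+O(1).
$$
Only finitely many $Z$ have $t(Z)$ below a given bound. Hence
$\omega_{k,d}(\xi)\leq8r^{k+1}\leq8(2C)^nd^{(k+1)/c}$.

For the lower bound put instead $r=\lfloor d^{1/c}\rfloor$ and $N=\binom{n+r}n$.
Take the forms \eqref{eq:small} for a small $\eta$, and set $x_0=1$. The
$N\times N$ matrix of their Taylor coefficients at $\xi$ has determinant $\gg1$
in absolute value. Expand it along the $c$ columns of the derivatives with
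respect to $x_1,\dots,x_c$. Each complementary minor contains the column of
values at $\xi$, so it is $\ll H^{\eta-c}$. Hence $c$ of the forms, say
$F_1,\dots,F_c$, have Jacobian $\gg H^{c-\eta}$ at $\xi$ with respect to these
variables. Newton's method, applied to the $F_i/H$ in the variables
$x_1,\dots,x_c$, gives a common zero $z$ with $\dist(\xi,z)\ll H^{2\eta-N}$ at
which the Jacobian is still nonzero.

Now cut $\Pp^n$ successively by $F_1,\dots,F_c$, keeping each time the component
over $\Qq$ through $z$. By the Jacobian criterion every cut lowers the dimension.
By {\bf\ref{prg:elim}}(a) we arrive at a subvariety $Z$ through $z$, of dimension
$k$ and degree at most $r^c\leq d$, with
$$
t(Z)\leq cr^{c-1}\log H+O(1).
$$
As $F_1(\xi)\neq0$, we have $\xi\notin Z$, so infinitely many $Z$ arise as
$H\to\infty$. Letting $\eta$ tend to $0$, we conclude that
$$
\omega_{k,d}(\xi)\geq\frac N{cr^{c-1}}\geq\frac{r^{k+1}}{n\cdot n!}
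\geq\frac{d^{(k+1)/c}}{2^n\,n\cdot n!}.\qedhere
$$
\end{proof}

\begin{remark}
For $k=n-1$ the order $d^n$ follows directly from Schmidt's theorem on linear
forms. For $k=0$, applying that theorem to a single coordinate gives only
$\omega_{0,d}(\xi)\leq d+1$. The exponent $(k+1)/(n-k)$ is the one which occurs
in the problem of constructing algebraic approximations to complex points,
studied by Philippon \cite{Ph} and Massold \cite{Ma}, and our lower bound uses
their device of intersecting hypersurfaces which pass close to $\xi$. The upper
bound shows that general algebraic points admit no better approximations, up to a
factor depending only on $n$. We do not claim that $C_1$ and $C_2$ are optimal.
\end{remark}
\end{prg}

\begin{thebibliography}{TTT}
\bibitem[BG]{BG} {\sc E.~Bombieri, W.~Gubler}, {\it Heights in Diophantine
Geometry}, Cambridge Univ. Press, 2006.
\bibitem[BP]{BP} {\sc E.~Bombieri, J.~Pila}, The number of integral points on
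arcs and ovals, {\it Duke Math. J.} {\bf 59} (1989) 337--357.
\bibitem[FW]{FW} {\sc G.~Faltings, G.~W\"ustholz}, Diophantine approximations on
projective spaces, {\it Invent. Math.} {\bf 116} (1994) 109--138.
\bibitem[Gr]{Gr} {\sc N.~Grieve}, On arithmetic inequalities for points of
bounded degree, {\it Res. Number Theory} {\bf 7} (2021); arXiv:1912.04186.
\bibitem[La]{La} {\sc M.~Laurent}, Sur quelques r\'esultats r\'ecents de
transcendance, {\it Ast\'erisque} {\bf 198--200} (1991) 209--230.
\bibitem[Le]{Le} {\sc A.~Levin}, On the Schmidt subspace theorem for algebraic
points, {\it Duke Math. J.} {\bf 163} (2014) 2841--2885.
\bibitem[Ma]{Ma} {\sc H.~Massold}, Diophantine approximation on varieties III:
Approximation of non-algebraic points by algebraic points, arXiv:0711.3645.
\bibitem[MR]{MR} {\sc D.~McKinnon, M.~Roth}, Seshadri constants, Diophantine
approximation, and Roth's theorem for arbitrary varieties, {\it Invent. Math.}
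{\bf 200} (2015) 513--583.
\bibitem[NP]{NP} {\sc Yu.~Nesterenko, P.~Philippon} (eds.), {\it Introduction to
Algebraic Independence Theory}, Lecture Notes in Math. 1752, Springer, 2001.
\bibitem[Ph]{Ph} {\sc P.~Philippon}, Approximations alg\'ebriques des points dans
les espaces projectifs I, {\it J. Number Theory} {\bf 81} (2000) 234--253.
\bibitem[RV]{RV} {\sc M.~Ru, P.~Vojta}, A birational Nevanlinna constant and its
consequences, {\it Amer. J. Math.} {\bf 142} (2020) 957--991.
\bibitem[RW1]{RW1} {\sc M.~Ru, J.~T.-Y.~Wang}, Diophantine approximation with
algebraic points of bounded degree, {\it J. Number Theory} {\bf 81} (2000)
110--119.
\bibitem[RW2]{RW2} {\sc M.~Ru, J.~T.-Y.~Wang}, A subspace theorem for
subvarieties, {\it Algebra Number Theory} {\bf 11} (2017) 2323--2337.
\bibitem[Sc]{Sc} {\sc W.~M.~Schmidt}, {\it Diophantine Approximation}, Lecture
Notes in Math. 785, Springer, 1980.
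\bibitem[Si1]{Si1} {\sc J.~H.~Silverman}, Lower bounds for height functions,
{\it Duke Math. J.} {\bf 51} (1984) 395--403.
\bibitem[Si2]{Si2} {\sc J.~H.~Silverman}, Arithmetic distance functions and
height functions in Diophantine geometry, {\it Math. Ann.} {\bf 279} (1987)
193--216.
\bibitem[TTT]{TTT} {\sc R.~Takloo-Bighash, S.~Tanimoto, Yu.~Tschinkel}, Manin's
conjecture for equivariant compactifications of algebraic groups and homogeneous
spaces, arXiv:2612.37749.
\bibitem[To]{To} {\sc B.~Totaro}, Tensor products in $p$-adic Hodge theory,
{\it Duke Math. J.} {\bf 83} (1996) 79--104.
\bibitem[Vo]{Vo} {\sc P.~Vojta}, {\it Diophantine Approximations and Value
Distribution Theory}, Lecture Notes in Math. 1239, Springer, 1987.
\bibitem[Wi]{Wi} {\sc E.~Wirsing}, On approximations of algebraic numbers by
algebraic numbers of bounded degree, {\it Proc. Sympos. Pure Math.} {\bf 20}
(1971) 213--247.
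\bibitem[Zh]{Zh} {\sc G.~Zhao}, A generalized Schmidt's subspace theorem for
algebraic points of bounded degree, arXiv:2502.08049.
\end{thebibliography}
\end{document}
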